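\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\begin{document}
\title{Uniform approximation in $L^p$ is not polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate from below the rank of the operators in the uniform
approximation property of $L^p$, $1<p<\infty$, $p\neq2$. There are $n$
Walsh functions which an operator of bounded norm can fix only if its rank
is at least $\exp(n^{c/\log\log n})$. Thus the uniformity function of
$L^p$ has no polynomial bound. Extensions to general Banach spaces are
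given: a space with a polynomial uniformity function has every type $s<2$
and every cotype $s>2$.
\end{abstract}

We begin with notation and background. All Banach spaces are real, and
$p'$ is the exponent conjugate to $p$. For a Banach space $X$ and
$\lambda\geq1$, let $k_X(\lambda,n)$ be the least $k\leq\infty$ with the
following property: for every subspace $E\subset X$ of dimension at most
$n$ there is an operator $T$ on $X$ with
$$T|_E={\rm Id},\qquad \|T\|\leq\lambda,\qquad \rank T\leq k .$$
This is the {\em uniformity function} of $X$. If for some $\lambda$ it is
finite for all $n$, then $X$ has the {\em uniform approximation property}.

P.F.X. M\"uller \cite{Mu} characterized by means of Carleson constants
the permutations of the Haar system that are isomorphisms of dyadic BMO,
and obtained $L^p$ estimates for level preserving permutations by
interpolation. He took these constants from P.W. Jones's proof \cite{Jo}
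that BMO and $H^1$ have the uniform approximation property. It is this
approximation problem that we pursue here. We ask how large the ranks have
to be on the scale of spaces leading from $H^1$ through $L^p$ to BMO.

For $L^p$, the partition argument of Pe{\l}czy\'nski and Rosenthal
\cite{PR} gives ranks at most $\exp(Cn\log n)$. Figiel, Johnson and
Schechtman \cite{FJS} showed that growth of exponential type cannot be
avoided at the end of the scale.

\begin{theorem}[\cite{FJS}]
For every $\lambda$ there is $\delta>0$ such that
$k_{L^1}(\lambda,n)\geq\exp(\delta\sqrt n)$ for all large $n$.
\end{theorem}

The space $L^\infty$ behaves similarly. So do $H^1$ and BMO, since
disjointly supported Haar functions span complemented copies of $\ell^1_N$
and $\ell^\infty_N$ in them. At the other extreme, Johnson and Pisier
\cite{JP} proved that a linear bound for $k_X(\lambda,n)$ characterizes
the weak Hilbert spaces. For $1<p<\infty$, $p\neq2$, this work left open
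whether $k_{L^p}$ has a polynomial bound; see the surveys \cite{Ca,JS}.
The earlier lower estimates known to us are fixed powers of $n$. Our main
result answers the question in the negative.

\begin{theorem}
Let $1<p<\infty$, $p\neq2$. There is $c=c(p)>0$ with the following
property. For every $\lambda\geq1$ and every $n\geq n_0(p,\lambda)$ there
is a set of at most $n$ Walsh functions such that each operator $T$ on
$L^p[0,1]$ which fixes them and has $\|T\|\leq\lambda$ satisfies
$$\rank T\geq\exp\left(n^{c/\log\log n}\right).$$
\end{theorem}

We treat $L^p$ first, where the argument is short, and then pass to
general Banach spaces in Theorems 3 and 4.

The proof compares averaged traces of $T$ along a chain of small steps.
This method is due to Enflo \cite{En} and was developed by Davie \cite{Da}
and Szankowski \cite{Sz}. Each step is an $\ell^r$ estimate for an
incidence relation over a finite field. Estimates of a similar kind were
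used for Schur multipliers by Lafforgue and de la Salle \cite{LS}. What
has to be found is a chain that starts from very few characters and ends
with the whole of a very large group. We obtain it from products of small
matrices.

Fix $2<r<\infty$ and put
$$\gamma=\frac12-\frac1r,\qquad t=\lceil 2/\gamma\rceil,\qquad
\eta=\frac{\gamma}{2t},\qquad C_1=32+\frac{2}{2^\gamma-1}.$$
Let $q$ be a power of $2$, let $\F$ be the field with $q$ elements, and
let $\chi:\F\to\{-1,1\}$ be a nontrivial additive character. Let $V$ be a
finite dimensional vector space over $\F$ with dual space $G$. Each
$v\in V$ defines a character $w_v(x)=\chi(\la x,v\ra)$ of $G$. For a
random vector $\xi$ in $V$ we write
$$\varphi_\xi(x)=\E\,w_\xi(x),\qquad x\in G .$$
If $\xi$ is uniformly distributed on a subspace, then $\varphi_\xi$ is the
indicator function of the annihilator of that subspace.

\begin{definition}
\begin{enumerate}
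\item A seminorm on the real functions on $G$ is {\em admissible} if
$$\|\one_S\circ h\|\leq|S|^{1/r}|H|^{\eta}$$
for every homomorphism $h$ of the additive group $G$ into a finite abelian
group $H$ and every $S\subset H$.
\item For random vectors $\xi,\xi'$ in $V$ we let $\rho(\xi,\xi')$ be the
supremum of $\|\varphi_\xi-\varphi_{\xi'}\|$ over all admissible
seminorms.
\end{enumerate}
\end{definition}

In checking admissibility we may assume that $h$ is onto. The quantity
$\rho$ depends only on the two distributions and satisfies the triangle
inequality. It has three further properties.
\begin{enumerate}
\item[(a)] If $L:V_1\to V$ is linear, then
$\rho(L\xi,L\xi')\leq\rho(\xi,\xi')$. Indeed
$\varphi_{L\xi}=\varphi_\xi\circ L^*$, and $f\mapsto\|f\circ L^*\|$ is
admissible whenever $\|\cdot\|$ is.
\item[(b)] If we condition on an auxiliary random variable, then
$\rho(\xi,\xi')$ is at most the average of the distances between the
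conditional distributions. This is the convexity of a seminorm.
\item[(c)] For any coupling, $\rho(\xi,\xi')\leq8\,\Prob(\xi\neq\xi')$.
Indeed, taking $h=w_v$ and $H=\{-1,1\}$ shows that
$\|w_v\|\leq2\cdot2^\eta\leq4$.
\end{enumerate}

Every step of the chain rests on the next lemma. Note that the estimate
does not depend on the number of rows.

\begin{lemma}
Let $a\geq2t$. Let $B$, $A$, $\Gamma$ be independent uniformly distributed
matrices over $\F$, of sizes $a\times t$, $t\times2t$ and $a\times2t$.
Then
$$\rho(BA,\Gamma)\leq C_1/q .$$
\end{lemma}

\noindent{\bf Proof:} We identify the $a\times2t$ matrices with
$\F^a\otimes\F^{2t}$. For $u\leq a$ and $v\leq2t$ define a random matrix
$\zeta_{u,v}$ as follows. Choose independently and uniformly a
$u$-dimensional subspace $U\subset\F^a$ and a $v$-dimensional subspace
$W\subset\F^{2t}$, and then a uniform element of $U\otimes W$. Thus
$\zeta_{a,2t}$ is distributed as $\Gamma$.

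\begin{claim}
If $1\leq v\leq u$, then
$\rho(\zeta_{u,v},\zeta_{u-1,v})\leq q^{1-\gamma u}$. If $1\leq u\leq v$,
then $\rho(\zeta_{u,v},\zeta_{u,v-1})\leq q^{1-\gamma v}$.
\end{claim}

\noindent{\bf Proof:} A uniform hyperplane in a uniform $u$-dimensional
subspace is a uniform $(u-1)$-dimensional subspace. We condition on $U$
and $W$ and choose bases in them. By (a) and (b) it suffices to compare
two random $u\times v$ matrices: a uniform matrix $\zeta$, and a matrix
$\zeta'$ which is uniform among those whose columns lie in a uniformly
chosen hyperplane $U'\subset\F^u$.

We have $\varphi_\zeta=\one_{\{0\}}$. The value $\varphi_{\zeta'}(z)$ is
the probability that all columns of $z$ lie on the line annihilating $U'$.
This line is uniformly distributed. Hence
$$\varphi_{\zeta'}-\varphi_\zeta=\frac{q-1}{q^u-1}\,\one_S ,$$
where $S$ is the set of $u\times v$ matrices of rank one. The coefficient
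is at most $q^{1-u}$, and $|S|\leq q^{u+v}$. Taking for $h$ the identity
map we get
$$\rho(\zeta,\zeta')\leq q^{\,1-u+(u+v)/r+\eta uv}.$$
Since $v\leq u$ and $v\leq2t$, the exponent is at most
$1-u(1-2/r-2t\eta)=1-\gamma u$. The second assertion follows in the same
way with rows and columns interchanged, because then $u\leq v\leq2t$. This
proves Claim 1.

\medskip
We move from $(a,2t)$ to $(t,t)$, always lowering by one an index which is
at least as large as the other. The lowered index exceeds $t$ and takes
each value at most twice. Since $\gamma t\geq2$, Claim 1 gives
$$\rho(\Gamma,\zeta_{t,t})\leq2\sum_{u>t}q^{1-\gamma u}
\leq\frac2q\sum_{j\geq1}2^{-\gamma j}=\frac{2}{(2^\gamma-1)q}.$$

It remains to compare $\zeta_{t,t}$ with $BA$. A uniform matrix whose
smaller side is $t$ has rank less than $t$ with probability at most
$\sum_{j\geq1}q^{-j}\leq2/q$. So $\zeta_{t,t}$ and $BA$ each have rank $t$
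with probability at least $1-4/q$. Both distributions are invariant under
multiplication by invertible matrices from the left and from the right.
Conditioned on having rank $t$, both are therefore uniform on the matrices
of rank $t$. Hence they can be coupled so as to differ with probability at
most $4/q$, and (c) gives $\rho(\zeta_{t,t},BA)\leq32/q$. This proves
Lemma 1.

\medskip
We now iterate. Let $d\geq1$, and let $V_d$ be the space of all families
of $t\times t$ matrices indexed by $\{0,1\}^d$. Its dual $G_d$ has
$$N=q^{\,t^22^d}$$
elements. Let $A_{j,i}$, where $1\leq j\leq d$ and $i\in\{0,1\}$, be
independent uniform $t\times t$ matrices. Define a random vector in $V_d$
by
$$\xi=\left(A_{1,i_1}A_{2,i_2}\cdots A_{d,i_d}\right)
_{(i_1,\ldots,i_d)\in\{0,1\}^d},$$
and let $\Lambda\subset V_d$ be its set of values.

\begin{lemma}
We have $|\Lambda|\leq q^{2t^2d}$. Every admissible seminorm on the
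functions on $G_d$ satisfies
$$\|\varphi_\xi-\one_{\{0\}}\|\leq C_1d/q .$$
\end{lemma}

\noindent{\bf Proof:} The first assertion counts the entries of the
matrices $A_{j,i}$. For $1\leq j\leq d$ put
$$\xi_j=\left(B_{i_1,\ldots,i_j}A_{j+1,i_{j+1}}\cdots A_{d,i_d}\right)
_{(i_1,\ldots,i_d)},$$
where the $B_{i_1,\ldots,i_j}$ are further independent uniform $t\times t$
matrices. Then $\xi_1$ is distributed as $\xi$. The vector $\xi_d$ is
uniform on $V_d$, so $\varphi_{\xi_d}=\one_{\{0\}}$.

Fix $j<d$ and condition on the matrices $A_{l,i}$ with $l\geq j+2$. We
regard a matrix of size $2^jt\times2t$ as an array of $t\times t$ blocks,
with rows indexed by $(i_1,\ldots,i_j)$ and columns by $i_{j+1}$.
Multiplying these blocks on the right by
$A_{j+2,i_{j+2}}\cdots A_{d,i_d}$ defines a linear map $L$ into $V_d$.

Let $B$ be the column of blocks $B_{i_1,\ldots,i_j}$, let
$A=(A_{j+1,0}\ \ A_{j+1,1})$, and let $\Gamma$ be the array of blocks
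$B_{i_1,\ldots,i_{j+1}}$. Then
$$\xi_j=L(BA),\qquad \xi_{j+1}=L\Gamma .$$
Lemma 1 together with (a) and (b) gives
$\rho(\xi_j,\xi_{j+1})\leq C_1/q$. Summing over $j$ proves Lemma 2.

\medskip
\noindent{\bf Comment.} The vector $\xi$ depends on $2t^2d$ elements of
the field, while the dimension of $V_d$ is $t^22^d$. Nevertheless no
admissible seminorm separates $\xi$ from the uniform distribution once $q$
is a large multiple of $d$. We show next that the operators on $L^p$ give
rise to such a seminorm.

\medskip
\noindent{\bf Proof of Theorem 2.} Let $r=\max(p,p')$ and $G=G_d$. The
additive group $G$ is a power of $\mathbb{Z}/2\mathbb{Z}$. We identify its
points with the dyadic intervals of length $1/N$ in such a way that its
characters become Walsh functions. The step functions on these intervals
form, up to normalization, an isometric copy of $\ell^p(G)$. Conditional
expectation is a projection of norm one onto it.

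Let $(\delta_x)$ be the unit vector basis. For an operator $T$ on
$\ell^p(G)$ and a function $f$ on $G$ put
$$[T,f]=\frac1N\sum_{x,y\in G}f(x+y)\la T\delta_x,\delta_y\ra,\qquad
\|f\|=\sup_{\|T\|\leq1}|[T,f]| .$$

\begin{claim}
This seminorm is admissible.
\end{claim}

\noindent{\bf Proof:} Let $h:G\to H$ be onto and let $S\subset H$. Every
element of $H$ is its own inverse, so
$$[T,\one_S\circ h]
=\frac1N\sum_{b\in H}\la T\one_{h^{-1}(b)},\one_{h^{-1}(b+S)}\ra
=\frac1N\sum_{b\in H}\la T\one_{h^{-1}(b+S)},\one_{h^{-1}(b)}\ra .$$
Each fibre of $h$ has $N/|H|$ points. If $\|T\|\leq1$, H\"older's
inequality bounds the absolute value of the first expression by
$|S|^{1/p'}$, and that of the second by $|S|^{1/p}$. The smaller of these
bounds is $|S|^{1/r}$. This proves Claim 2.

\medskip
Suppose that $q\geq2C_1\lambda d$. Let $T$ be an operator on $L^p$ of norm
at most $\lambda$ which fixes $w_v$ for all $v\in\Lambda$. We restrict $T$
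to the step functions and compose with the conditional expectation. This
gives an operator $T_0$ on $\ell^p(G)$ which fixes the same functions and
has no larger norm or rank. For $v\in\Lambda$,
$$[T_0,w_v]=\frac1N\la T_0w_v,w_v\ra=1 .$$
Therefore $[T_0,\varphi_\xi]=1$. On the other hand
$[T_0,\one_{\{0\}}]=\tr T_0/N$. By Lemma 2 and Claim 2,
$$\left|1-\frac{\tr T_0}{N}\right|\leq\frac{\lambda C_1d}{q}\leq\frac12 .$$
The operator $T_0$ has at most $\rank T$ nonzero eigenvalues, each of
modulus at most $\lambda$. Hence
\begin{equation}\label{rank}
\rank T\geq N/(2\lambda).
\end{equation}

It remains to choose $q$ and $d$. We allow for a fixed constant $M\geq1$,
which is needed later; here $M=1$. Given a large $n$, let $q$ be the power
of $2$ with
$$2C_1M\lambda\log_2n\leq q<4C_1M\lambda\log_2n,$$
and put
$$d=\left\lfloor\frac{\log_2n}{2t^2\log_2q}\right\rfloor .$$
Then $q^{2t^2d}\leq n$ and $q\geq2C_1M\lambda d$. For $n$ large in terms
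of $r$, $M$ and $\lambda$ we have $\log_2q\leq2\log_2\log_2n$, and
$$d\geq\frac{\log_2n}{5t^2\log_2\log_2n}\geq1 .$$
Consequently, with $c=1/(10t^2)$,
\begin{equation}\label{choice}
\frac{\sqrt N}{2\lambda M}\geq q^{\,t^22^{d-1}-1}\geq\exp(2^d)
\geq\exp\left(n^{c/\log\log n}\right).
\end{equation}
Together with (\ref{rank}) this proves Theorem 2.

\medskip
\noindent{\bf Remark:} 1) Let $E$ be the span of the $w_v$,
$v\in\Lambda$. The conditional expectation fixes $E$ and has rank $N$. By
(\ref{rank}), no operator of norm at most $\lambda$ improves on this rank
by more than the factor $2\lambda$. In particular every
$\lambda$-complemented subspace containing $E$ has dimension at least
$N/(2\lambda)$.

2) The Haar system is unconditional in $L^p$, so the projections onto its
subsystems have norm at most some $C_p$. Let $U$ be an automorphism of
$L^p$ with $C_p\|U\|\,\|U^{-1}\|\leq\lambda$. Conjugating these
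projections by $U$, we see that $U(E)$ does not lie in the span of fewer
than $\exp(n^{c/\log\log n})$ Haar functions. By contrast, $E$ is
$2$-isomorphic to a subspace of $\ell^p_m$ with $m$ polynomial in $n$
\cite{BLM}, and $\ell^p_m$ is spanned by $m$ disjoint Haar functions.

\medskip
\noindent{\bf Extensions to other Banach spaces:} The argument does not
need complemented copies of $\ell^p_N$. It is enough that the type or the
cotype of the space stays away from $2$.

Let $(\epsilon_x)$ be independent random signs. A space $Z$ has type $s$
with constant $\tau$ if
$$\Big(\E\Big\|\sum\epsilon_xz_x\Big\|^2\Big)^{1/2}
\leq\tau\Big(\sum\|z_x\|^s\Big)^{1/s}$$
for all finite families $(z_x)$ in $Z$. Cotype is defined by the reverse
inequality. The space is $K$-convex with constant $\kappa$ if the
Rademacher projections $g\mapsto\sum\epsilon_x\E(\epsilon_xg)$ have norm
at most $\kappa$ on $L^2(Z)$.

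\begin{theorem}
Let $X$ be $K$-convex. Suppose that $X$ fails to have type $s$ for some
$s<2$, or fails to have cotype $s$ for some $s>2$. Then there is $c>0$
such that for every $\lambda\geq1$ and all $n\geq n_0(X,\lambda)$,
$$k_X(\lambda,n)\geq\exp\left(n^{c/\log\log n}\right).$$
\end{theorem}

\begin{theorem}
Let $X$ be any Banach space. If $k_X(\lambda,n)$ is bounded by a
polynomial in $n$ for some $\lambda$, then $X$ has type $s$ for every
$s<2$ and cotype $s$ for every $s>2$.
\end{theorem}

In Theorem 4 one cannot conclude that $X$ has both type $2$ and cotype
$2$. By Kwapie\'n's theorem $X$ would then be isomorphic to a Hilbert
space, whereas all weak Hilbert spaces have a linear uniformity function
\cite{JP}.

We use the following classical facts.
\begin{enumerate}
\item[(F1)] If $Z$ is infinite dimensional and $p(Z)$ is the supremum of
its types, then $Z$ contains $2$-isomorphic copies of $\ell^{p(Z)}_N$ for
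all $N$ \cite{MP}.
\item[(F2)] $Z$ is $K$-convex if and only if $p(Z)>1$ \cite{Pi2}. The dual
of a $K$-convex space is $K$-convex.
\item[(F3)] An $m$-dimensional space is $K$-convex with constant at most
$C\log(m+1)$, where $C$ is absolute \cite{Pi1}.
\item[(F4)] (Local reflexivity.) Let $Y\subset X^{**}$ and
$Y'\subset X^*$ be finite dimensional. Then there is an operator
$Y\to X$ of norm at most $2$ which preserves the pairing with $Y'$.
\end{enumerate}

The part played above by the unit vectors is taken over by the following
systems.

\begin{definition}
Let $1\leq s\leq p<2$ and $M\geq1$. A biorthogonal system
$(u_x,u_x^*)_{x\in G}$ in $X\times X^*$ is a {\em $(p,s,M)$-system} if its
two families can be named $(e_x)$ and $(y_x)$, in either order, so that
the following holds.
\begin{enumerate}
\item $\|\sum a_xe_x\|\leq(\sum|a_x|^p)^{1/p}$ for all scalars $a_x$.
\item Put $\sigma(D)=(\E\|\sum_{x\in D}\epsilon_xy_x\|^2)^{1/2}$. Then for
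every nonempty $D\subset G$,
$$\frac1N\sum_{g\in G}\sigma(g+D)\leq M\,N^{1/p'}(|D|/N)^{1/s'} .$$
\end{enumerate}
\end{definition}

\begin{lemma}
Let $X$ have a $(p,s,M)$-system indexed by $G=G_d$, where $r\leq p'$ and
$1/s-1/p\leq\eta$. If $q\geq2C_1M\lambda d$, then
$$k_X(\lambda,q^{2t^2d})\geq\frac{\sqrt N}{2\lambda M}.$$
\end{lemma}

\noindent{\bf Proof:} For an operator $T$ on $X$,a choice of signs $\epsilon$ and a function $f$ on $G$ put
$$[T,f]_\epsilon=\frac1N\sum_{x,x'\in G}f(x+x')\,\epsilon_x\epsilon_{x'}
\la Tu_x,u_{x'}^*\ra,\qquad
\|f\|=\E\sup_{\|T\|\leq1}|[T,f]_\epsilon| .$$
Let $h:G\to H$ be onto and let $S\subset H$ be nonempty. As in Claim 2 we
can group the terms in two ways. We choose the way in which the $e_x$ are
summed over single fibres. For $\|T\|\leq1$ this gives
$$|[T,\one_S\circ h]_\epsilon|\leq\frac1N\sum_{b\in H}
\Big(\frac{N}{|H|}\Big)^{1/p}
\Big\|\sum_{x\in h^{-1}(b+S)}\epsilon_xy_x\Big\| .$$
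We take expectations and apply Definition 2 to $D=h^{-1}(S)$. The result is
$$\|\one_S\circ h\|\leq\Big(\frac{|H|}{N}\Big)^{1/p'}M\,N^{1/p'}
\Big(\frac{|S|}{|H|}\Big)^{1/s'}=M\,|S|^{1/s'}|H|^{1/s-1/p}.$$
Since $s'\geq p'\geq r$, the seminorm $\|\cdot\|/M$ is admissible. By
Lemma 2 there is a choice of signs such that, for every operator $T$,
$$|[T,\varphi_\xi-\one_{\{0\}}]_\epsilon|\leq\|T\|\,MC_1d/q .$$

We fix these signs and let $E$ be the span of the vectors
$\sum_xw_v(x)\epsilon_xu_x$, $v\in\Lambda$. Its dimension is at most
$q^{2t^2d}$. Suppose that $T|_E={\rm Id}$ and $\|T\|\leq\lambda$. By
biorthogonality $[T,w_v]_\epsilon=1$ for $v\in\Lambda$. It follows that
$$\tr(PT)=\sum_x\la Tu_x,u_x^*\ra\geq N/2,\qquad\mbox{where}\quad
Pz=\sum_x\la z,u_x^*\ra u_x .$$
Either $P$ or its adjoint is the map $z\mapsto\sum\la z,y_x\ra e_x$, and
$$\Big\|\sum\la z,y_x\ra e_x\Big\|
\leq N^{1/p-1/2}\Big(\sum|\la z,y_x\ra|^2\Big)^{1/2}
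\leq N^{1/p-1/2}\sigma(G)\|z\|\leq M\sqrt N\,\|z\| .$$
Thus $N/2\leq\lambda M\sqrt N\,\rank T$. This proves Lemma 3.

\begin{lemma}
Let $1\leq s\leq p<2$. Let $Z$ have type $s$ with constant $\tau$ and be
$K$-convex with constant $\kappa$. Suppose that $(e_x)_{x\in G}$ in $Z$
satisfies
$$\tfrac12\Big(\sum|a_x|^p\Big)^{1/p}\leq\Big\|\sum a_xe_x\Big\|
\leq\Big(\sum|a_x|^p\Big)^{1/p}.$$
Then there are $y_x\in Z^*$ such that $(e_x,y_x)$ is a
$(p,s,11\tau\kappa)$-system.
\end{lemma}

\noindent{\bf Proof:} We give $Z^G$ the norm
$(z_x)\mapsto\|\sum\epsilon_xz_x\|_{L^2(Z)}$. Consider the families of the
form $z_x=\sum_{x'}a_{x,x'}e_{x'}$. For each $x$ we have
$|a_{x,x}|^p\leq\E|\sum_{g}\epsilon_ga_{g,x}|^p$. Hence
$$\Big|\sum_xa_{x,x}\Big|\leq N^{1/p'}\Big(\sum_x|a_{x,x}|^p\Big)^{1/p}
\leq2N^{1/p'}\Big\|\sum_x\epsilon_xz_x\Big\|_{L^2(Z)} .$$
We extend the functional $\sum a_{x,x}$ to $Z^G$ by the Hahn--Banach
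theorem. This gives $y_x\in Z^*$, biorthogonal to the $e_x$, with
\begin{equation}\label{hb}
\Big|\sum_x\la z_x,y_x\ra\Big|
\leq2N^{1/p'}\Big\|\sum_x\epsilon_xz_x\Big\|_{L^2(Z)}
\qquad\mbox{for all }(z_x)\in Z^G .
\end{equation}

Let $D_1,\ldots,D_J\subset G$ be disjoint, and let $g_1,\ldots,g_J$ lie in
the unit ball of $L^2(Z)$. Put $z_x=\E(\epsilon_xg_j)$ for $x\in D_j$, and
$z_x=0$ for all other $x$. By $K$-convexity each sum
$\sum_{x\in D_j}\epsilon_xz_x$ has norm at most $\kappa$ in $L^2(Z)$.
These sums are independent and symmetric. The type inequality and
Minkowski's inequality therefore bound the norm of their total by
$\tau\kappa J^{1/s}$. Moreover
$$\sum_x\la z_x,y_x\ra
=\sum_j\E\Big\la g_j,\sum_{x\in D_j}\epsilon_xy_x\Big\ra .$$
We apply (\ref{hb}) and take the supremum over the $g_j$ to obtain
\begin{equation}\label{disjoint}
\sum_{j=1}^J\sigma(D_j)\leq2\tau\kappa\,N^{1/p'}J^{1/s}.
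\end{equation}

Now let $D\subset G$ be nonempty. Put $\theta=|D|/N$ and
$J=\lfloor1/\theta\rfloor$, so that $J\geq1/(2\theta)$. Choose
$x_1,\ldots,x_J\in G$ independently and uniformly, and let
$$D_j=(x_j+D)\setminus\bigcup_{i\neq j}(x_i+D).$$
These sets are disjoint. Given $x_j$, every point of $x_j+D$ belongs to
$D_j$ with the same probability $(1-\theta)^{J-1}\geq1/e$. By convexity of
the norm, the conditional mean of $\sigma(D_j)$ is at least
$\sigma(x_j+D)/e$. Averaging (\ref{disjoint}) thus gives
$$\frac1N\sum_{g\in G}\sigma(g+D)\leq2e\,\tau\kappa\,N^{1/p'}J^{-1/s'}
\leq4e\,\tau\kappa\,N^{1/p'}\theta^{1/s'} .$$
Since $4e<11$, this proves Lemma 4.

\medskip
\noindent{\bf Proof of Theorem 3.} If $X^*$ has type $s$, then $X$ has
cotype $s'$. The hypothesis therefore gives $p=p(Z)<2$ for $Z=X$ or for
$Z=X^*$. By (F2), $Z$ is $K$-convex and $p>1$. Let $r=p'$, and choose
$s\in(1,p)$ with $1/s-1/p\leq\eta$. Then $Z$ has type $s$.

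By (F1) and Lemma 4, $Z$ has a $(p,s,M_0)$-system indexed by $G_d$, with
$M_0$ independent of $q$ and $d$. If $Z=X^*$, the $y_x$ lie in $X^{**}$,
and we move them into $X$ by (F4). In both cases $X$ has a
$(p,s,2M_0)$-system. We choose $q$ and $d$ as in the proof of Theorem 2,
with $M=2M_0$. Lemma 3 and (\ref{choice}) then give the assertion.

\medskip
\noindent{\bf Proof of Theorem 4.} Suppose that
$k_X(\lambda,n)\leq Cn^\beta$ for all $n$. By Theorem 3 it suffices to
show that $X$ is $K$-convex. Assume that it is not. By (F1) and (F2), $X$
contains $2$-isomorphic copies of $\ell^1_N$ for all $N$.

Let $r=4$, and fix $d$ with $2^{d-1}>2\beta d$. For a large $q$, choose
$(e_x)_{x\in G_d}$ in $X$ as in Lemma 4, with $p=1$. By hypothesis there
is an operator $R$ of norm at most $\lambda$ which fixes the $e_x$ and
whose range $Z$ has dimension at most $CN^\beta$. By (F3), $Z$ is
$K$-convex with constant $O(\log q)$ as $q\to\infty$.

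We apply Lemma 4 to $Z$ with $p=s=1$ and $\tau=1$, and compose the
resulting functionals with $R$. This gives a $(1,1,M)$-system in $X$ with
$M=O(\log q)$. For large $q$ we have $q\geq2C_1M\lambda d$, so Lemma 3
yields
$$C\,q^{2t^2d\beta}\geq k_X(\lambda,q^{2t^2d})
\geq\frac{q^{\,t^22^{d-1}}}{2\lambda M}.$$
By the choice of $d$ this is false for large $q$. Theorem 4 is proved.

\medskip
\noindent{\bf Remark}

1) A recent preprint \cite{OA} proves that a space with the approximation
property is $K$-convex as soon as it and its dual have finite cotype.
Granting this result, $K$-convexity can be dropped from Theorem 3. If $X$
fails the approximation property, then $k_X(\lambda,n)=\infty$ for large
$n$. If $X$ has it and is not $K$-convex, then $X$ or $X^*$ has no finite
cotype, and so contains the spaces $\ell^\infty_N$ uniformly \cite{MP}. We
take their unit vectors as the $y_x$, and Hahn--Banach extensions of the
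coordinate functionals as the $e_x$. After using (F4) if necessary and
rescaling, we have a $(1,1,M)$-system in $X$ with an absolute constant
$M$. Lemma 3 applies to it. Theorems 2, 3 and 4 as stated do not depend on
\cite{OA}.

2) We have not determined the exact growth of $k_{L^p}$. Theorem 2 and
\cite{PR} give, for $\lambda>1$ and large $n$,
$$n^{c/\log\log n}\leq\log k_{L^p}(\lambda,n)\leq Cn\log n .$$
The factor $\log\log n$ comes from the requirement that $q$ exceed the
number $d$ of steps in Lemma 2. We do not know whether it can be removed.

\end{document}
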